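\documentclass[11pt]{amsart}
\usepackage[top=1.5in, bottom=1.5in, left=1.4in, right=1.4in]{geometry}
\usepackage{amssymb,amsthm,mathtools,tikz,hyperref}

\newcommand{\J}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\jag}{\mathrm{jag}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{The search complexity of order ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{search complexity} of a finite poset $P$ is the number of membership queries needed, in the worst case, to identify an unknown order ideal of $P$. If $P$ has $i(P)$ order ideals, then at least $\log_2 i(P)$ queries are needed, and Linial and Saks proved in 1985 that about $3.73\log_2 i(P)$ suffice. We determine the optimal constant in their theorem: it is $2$. The result follows from an exact halving theorem for \emph{$2$-families}, the subsets of $P$ with no three-element chain. Every nonempty finite poset has an element $x$ such that at least half of all $2$-families contain an element $\le x$, and at least half contain an element $\ge x$. The proof uses the toggle-symmetry of Chan, Haddadan, Hopkins and Moci, and weights that resemble their rook placements.
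\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Suppose that someone has chosen an order ideal $I$ of a finite poset $P$, and that we must find it by asking questions of the form ``is $x\in I$?'' Each question may depend on the earlier answers. Write $c(P)$ for the number of questions that the best strategy needs in the worst case, and $i(P)$ for the number of order ideals of $P$. Each answer is one bit, so $c(P)\ge \log i(P)$. (All logarithms are to base $2$.) On a chain, binary search meets this bound up to rounding. Other posets are harder. The four-element poset below has only seven order ideals, which are shown in black:

\medskip
\begin{center}
\begin{tikzpicture}[scale=0.8]
\foreach \s/\ca/\cb/\cc/\cd in {0/white/white/white/white,
  2/black/white/white/white, 4/white/black/white/white,
  6/black/black/white/white, 8/black/black/black/white,
  10/black/black/white/black, 12/black/black/black/black}{
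\begin{scope}[shift={(\s,0)}]
\draw (0,0)--(0,1)--(1,0)--(1,1)--(0,0);
\draw[fill=\ca] (0,0) circle (0.12);
\draw[fill=\cb] (1,0) circle (0.12);
\draw[fill=\cc] (0,1) circle (0.12);
\draw[fill=\cd] (1,1) circle (0.12);
\end{scope}}
\end{tikzpicture}
\end{center}
\medskip

\noindent Yet three questions are not enough. Changing the color of any one element of the middle ideal gives another ideal, so we cannot be sure of the middle ideal until we have asked about all four elements. The same happens for the poset $K_{m,m}$ in which $m$ minimal elements all lie below $m$ maximal elements. It has $2^{m+1}-1$ ideals and needs $2m$ questions, about twice the information-theoretic bound. Can a poset be worse than this? We show that it cannot.

\begin{thm}\label{thm:search}
Every nonempty finite poset $P$ satisfies
\[
\log i(P)\ \le\ c(P)\ \le\ 2\log i(P)-1 .
\]
Moreover, for each $m\ge1$, every poset with at most $2^{m+1}$ order ideals has $c(P)\le 2m$, and $K_{m,m}$ attains this bound. In particular $\sup_P c(P)/\log i(P)=2$.
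\end{thm}

This search problem was studied by Linial and Saks \cite{LS1,LS2}, in connection with locating a key in a partially ordered data structure. They proved that every nonempty poset has a \emph{central element}, one that lies in a fraction between $\delta_0$ and $1-\delta_0$ of the order ideals, where $\delta_0=(3-\log 5)/4\approx0.17$. Always asking about a central element gives
\[
c(P)\le \frac{\log i(P)}{2-\log(1+\log 5)}\approx 3.73\,\log i(P).
\]
This left the best constant somewhere between $2$ and $3.73$. Faigle, Lov\'asz, Schrader and Tur\'an \cite{FLST} obtained better constants for trees, series-parallel orders and interval orders, and Hansel \cite{Hansel} found $c(P)$ exactly for Boolean lattices. We know of no earlier improvement on $3.73$ for general posets.

A better central element theorem would not close the gap. By an example of Shearer reported by Linial and Saks, $\delta_0$ cannot be raised beyond about $0.197$, so their argument cannot give a constant below about $3.16$. We therefore measure progress by counting something other than ideals, for which a perfect split turns out to exist. Our main theorem is the following.

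\begin{thm}\label{thm:halving}
Every nonempty finite poset $P$ has an element $x$ such that
\begin{equation}\label{e:halving}
t(P\setminus\dn x)\le \tfrac12\,t(P)\qquad\text{and}\qquad t(P\setminus\up x)\le\tfrac12\,t(P).
\end{equation}
Consequently $c(P)\le\log t(P)$.
\end{thm}

\noindent In this statement:
\begin{itemize}
\item $t(Q)$ is the number of \emph{$2$-families} of a poset $Q$, that is, of subsets containing no three-element chain;
\item $\dn x=\{y: y\le x\}$ and $\up x=\{y:y\ge x\}$, so $P\setminus\dn x$ and $P\setminus\up x$ are the elements that remain undecided after the answers ``yes'' and ``no'' about $x$.
\end{itemize}
A $2$-family is a union of two antichains, so $t(P)\le i(P)^2$. This is the source of the constant $2$. If $P$ itself has no three-element chain, then all the inequalities $c(P)\le \log t(P)\le \#P$ are equalities (Remark~\ref{rem:height2}).

The notion of toggle-symmetry comes from the work of Chan, Haddadan, Hopkins and Moci \cite{CHHM} on expected jaggedness. They call a distribution on order ideals \emph{toggle-symmetric} if each element is as likely to be addable as to be removable. They use this symmetry to simplify the expectations of certain local statistics, and then sum those statistics against a system of weights, a \emph{rook placement}, chosen so that what remains can be evaluated. Our proof has two similar steps. In Section~\ref{sec:toggle}, toggle-symmetry of the uniform distribution on $2$-families gives a formula for the amount by which each inequality in \eqref{e:halving} holds or fails. In Section~\ref{sec:main} we sum these amounts over the toggleable elements of an order ideal, with weights that force the sum to have the right sign.

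Our weights are named after those of \cite{CHHM}. Theirs satisfy row and column equations, while ours satisfy inequalities coming from the supermodularity of $\log i$. The solution that we use is the greedy vector of Edmonds \cite{Edmonds} and Shapley \cite{Shapley}. From Linial and Saks \cite{LS2} we borrow the plan of examining the boundary of a threshold ideal with the help of a correlation inequality, although we do not use their theorem. Theorem~\ref{thm:search} is deduced in \S\ref{ssec:constant}, the key location problem is treated in \S\ref{ssec:key}, and Section~\ref{sec:open} lists some open questions.

Here is Theorem~\ref{thm:halving} in a small case.

\begin{example}\label{ex:small}
Let $P$ have four elements, with $p_1<p_2<p_3$ and $p_1<p_4$. Only two subsets contain a three-element chain, so $t(P)=14$. The counts in \eqref{e:halving} are:
\[
\begin{array}{c|cccc}
x & p_1&p_2&p_3&p_4\\ \hline
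t(P\setminus\dn x)&8&4&2&4\\
t(P\setminus\up x)&1&4&8&7
\end{array}
\]
Thus $p_2$ and $p_4$ satisfy \eqref{e:halving}, while $p_1$ and $p_3$ do not. The theorem gives $c(P)\le\lfloor\log 14\rfloor=3$. Since $P$ has seven order ideals, $c(P)=3$.
\end{example}

\section{Toggle-symmetry for $2$-families}\label{sec:toggle}

We follow \cite[Ch.~3]{EC1} for poset terminology. All posets are finite, and subsets carry the induced order. An \emph{ideal} is a down-closed subset and a \emph{filter} is an up-closed subset. We write $\J(P)$ for the set of ideals, so $i(P)=\#\J(P)$ and $i(\emptyset)=1$. The number $i(P)$ also counts the filters of $P$ and the antichains of $P$. For $S\subseteq P$, we write $\dn S$ and $\up S$ for the ideal and the filter that $S$ generates, and $\min S$ and $\max S$ for its sets of minimal and maximal elements.

\subsection{Toggling order ideals}

An element $p$ is \emph{toggleable} in an ideal $I$ if the symmetric difference $I\triangle\{p\}$ is again an ideal \cite{CF}. This happens exactly when $p\in\max I$ or $p\in\min(P\setminus I)$. As in \cite{CHHM}, the number of toggleable elements is the \emph{jaggedness} $\jag(I)$. It gives the lower bound that we used in the introduction.

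\begin{lemma}\label{lem:jag}
When the unknown ideal is $I$, a correct strategy asks about every element that is toggleable in $I$. Hence $c(P)\ge\jag(I)$ for all $I\in\J(P)$.
\end{lemma}

\begin{proof}
If a toggleable element $p$ is not asked about, then the ideals $I$ and $I\triangle\{p\}$ produce the same answers.
\end{proof}

Upper bounds come from the following recursion.

\begin{lemma}\label{lem:recursion}
For every $x\in P$ we have $c(P)\le 1+\max\{c(P\setminus\dn x),\,c(P\setminus\up x)\}$.
\end{lemma}

\begin{proof}
Ask about $x$. If $x\in I$, then $I\supseteq\dn x$, and it remains to find the ideal $I\setminus\dn x$ of $P\setminus\dn x$. If $x\notin I$, then $I$ is an ideal of $P\setminus\up x$.
\end{proof}

\subsection{Toggling $2$-families}

The $2$-families of a poset are the case $k=2$ of the $k$-families of Greene and Kleitman \cite{GK}. We first compare their number with the number of ideals.

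\begin{lemma}\label{lem:count}
For every poset $P$ we have $t(P)\le\binom{i(P)}{2}+1$.
\end{lemma}

\begin{proof}
Send a nonempty $2$-family $Z$ to the unordered pair $\{\min Z,\ Z\setminus\min Z\}$. Both members are antichains, because $Z$ has no three-element chain. They are distinct, because they are disjoint and the first is nonempty. Their union is $Z$, so the map is injective.
\end{proof}

From now on, $\PP$ refers to a uniformly random $2$-family $Z$ of $P$. The $2$-families of a subposet $Q\subseteq P$ are the $2$-families of $P$ contained in $Q$, so
\[
t(Q)/t(P)=\PP(Z\subseteq Q).
\]

\begin{definition}
For $p\in P$, let $d_p(Z)$ be the largest number of elements in a chain of $Z$ lying strictly below $p$. Let $u_p(Z)$ be the largest number of elements in a chain of $Z$ lying strictly above $p$.
\end{definition}

A chain below $p$ and a chain above $p$ together form a chain, so $d_p+u_p\le2$. Neither statistic depends on whether $p\in Z$, and $Z\cup\{p\}$ is a $2$-family if and only if $d_p+u_p\le1$. So $p$ can be toggled into or out of $Z$, in the general sense of Striker \cite{Striker}, exactly when $d_p+u_p\le1$, and toggling it preserves $d_p$ and $u_p$. The uniform distribution on $2$-families is therefore toggle-symmetric, even after conditioning on the values of $d_p$ and $u_p$. This has the following consequence.

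\begin{lemma}\label{lem:toggle}
For every $p\in P$,
\begin{align}
\frac{t(P\setminus\dn p)}{t(P)}&=\frac12+\frac12\Bigl(\PP(u_p=2)-\PP(d_p\ge1)\Bigr),\label{e:down}\\
\frac{t(P\setminus\up p)}{t(P)}&=\frac12+\frac12\Bigl(\PP(d_p=2)-\PP(u_p\ge1)\Bigr).\label{e:up}
\end{align}
\end{lemma}

\begin{proof}
The family $Z$ avoids $\dn p$ if and only if $d_p=0$ and $p\notin Z$. Exactly one of the following three events occurs.
\begin{itemize}
\item $d_p\ge1$. Then $Z$ meets $\dn p$.
\item $u_p=2$. Then $d_p=0$ and $p\notin Z$, so $Z$ avoids $\dn p$.
\item $d_p=0$ and $u_p\le1$. Toggling $p$ is an involution on this event which exchanges the families that meet $\dn p$ with those that avoid it.
\end{itemize}
Hence $Z$ avoids $\dn p$ with probability
\[
\PP(u_p=2)+\tfrac12\bigl(1-\PP(u_p=2)-\PP(d_p\ge1)\bigr),
\]
which is \eqref{e:down}. Equation \eqref{e:up} is \eqref{e:down} for the dual poset.
\end{proof}

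\section{Halving elements in arbitrary posets}\label{sec:main}

The correction terms in Lemma~\ref{lem:toggle} can have either sign, as Example~\ref{ex:small} shows. In this section we prove that they are nonpositive on average over the toggleable elements of any ideal, provided that the average is correctly weighted. Theorem~\ref{thm:halving} will follow from one choice of the ideal.

\begin{thm}\label{thm:main}
Let $D$ be any ideal of a poset $P$. Put $A=\max D$ and $B=\min(P\setminus D)$. There are real numbers $r_p\ge1$, for $p\in A\cup B$, such that
\begin{equation}\label{e:main}
\sum_{a\in A}r_a\left(\frac{t(P\setminus\dn a)}{t(P)}-\frac12\right)
+\sum_{b\in B}r_b\left(\frac{t(P\setminus\up b)}{t(P)}-\frac12\right)\le0 .
\end{equation}
\end{thm}

We need one outside result, the FKG inequality for the uniform measure.

\begin{thm}[Fortuin--Kasteleyn--Ginibre \cite{FKG}]\label{thm:fkg}
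Let $L$ be a finite distributive lattice and let $\mathcal X,\mathcal Y\subseteq L$. If $\mathcal X$ and $\mathcal Y$ are both down-closed, then
\[
\#(\mathcal X\cap\mathcal Y)\cdot\#L\ \ge\ \#\mathcal X\cdot\#\mathcal Y .
\]
If one is up-closed and the other is down-closed, then the reverse inequality holds.
\end{thm}

Let $R$ and $R'$ be ideals of a poset. Then $\J(R)$ and $\J(R')$ are down-closed subsets of the distributive lattice $\J(R\cup R')$, and their intersection is $\J(R\cap R')$. So Theorem~\ref{thm:fkg} gives the well-known inequality
\begin{equation}\label{e:super}
i(R)\,i(R')\le i(R\cap R')\,i(R\cup R').
\end{equation}

We now describe the weights. For a set $S$ of weighted elements, write $r(S)=\sum_{p\in S}r_p$.

\begin{definition}\label{def:rook}
A \emph{lower rook placement} on a poset $Q$ is an assignment of real weights $r_p\ge1$ to the elements $p\in\min Q$ such that
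\begin{itemize}
\item $r(\min Q)=\log i(Q)$;
\item $r(R\cap\min Q)\ge\log i(R)$ for every ideal $R$ of $Q$.
\end{itemize}
An \emph{upper rook placement} on $Q$ is a lower rook placement on the dual of $Q$. Thus it is supported on $\max Q$, and its inequalities are indexed by the filters of $Q$.
\end{definition}

One may picture $r_p$ rooks standing on $p$ and attacking everything above $p$. There are $\log i(Q)$ rooks in all, and each ideal $R$ must be attacked by at least $\log i(R)$ of them.

\begin{lemma}\label{lem:rook}
Every poset has a lower rook placement and an upper rook placement.
\end{lemma}

\begin{proof}
By duality it is enough to construct a lower one. List $\min Q$ as $m_1,\dots,m_k$, and put
\[
Q_j=Q\setminus\up\{m_{j+1},\dots,m_k\}\qquad(0\le j\le k).
\]
These are ideals with $\emptyset=Q_0\subseteq Q_1\subseteq\dots\subseteq Q_k=Q$, and
$m_j\in Q_j\setminus Q_{j-1}\subseteq\up m_j$. Define
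\[
r_{m_j}=\log i(Q_j)-\log i(Q_{j-1}).
\]
The weights sum to $\log i(Q)$. Each ideal $I$ of $Q_{j-1}$ yields two ideals $I$ and $I\cup\{m_j\}$ of $Q_j$, and all of these are distinct, so $r_{m_j}\ge1$.

Let $R$ be an ideal of $Q$, and put $R_j=R\cap Q_j$. If $m_j\notin R$, then $R$ misses $\up m_j$, so $R_j=R_{j-1}$. If $m_j\in R$, we apply \eqref{e:super} to $R_j$ and $Q_{j-1}$. Their intersection is $R_{j-1}$ and their union is an ideal of $Q_j$, so
\[
i(R_j)\,i(Q_{j-1})\le i(R_{j-1})\,i(Q_j).
\]
That is, $\log i(R_j)-\log i(R_{j-1})\le r_{m_j}$. Summing over $j$ gives $\log i(R)\le r(R\cap\min Q)$.
\end{proof}

For the next two lemmas we fix an ideal $D$ of $P$, and put
\[
F=P\setminus D,\qquad A=\max D,\qquad B=\min F.
\]
We also fix an upper rook placement $(r_a)_{a\in A}$ on $D$ and a lower rook placement $(r_b)_{b\in B}$ on $F$. Either of $D$ and $F$ may be empty.

A $2$-family $Z$ is the disjoint union of four antichains. From top to bottom they are
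\begin{equation}\label{e:layers}
\begin{aligned}
X(Z)&=\max(Z\cap F), &\qquad V(Z)&=(Z\cap F)\setminus X(Z),\\
Y(Z)&=(Z\cap D)\setminus W(Z), &\qquad W(Z)&=\min(Z\cap D).
\end{aligned}
\end{equation}
We will hold $X(Z)$ and $Y(Z)$ fixed and let the other two vary. Say that $(X,Y)$ is \emph{feasible} if $X=X(Z)$ and $Y=Y(Z)$ for some $2$-family $Z$. For a feasible pair, define
\begin{align*}
R&=\{p\in F:\ p<x\text{ for some }x\in X\},\\
\G&=\{\text{antichains }W\subseteq D:\ \text{each }y\in Y\text{ satisfies }y>w\text{ for some }w\in W\}.
\end{align*}
The set $R$ is an ideal of $F$. The set $\G$ is nonempty, by feasibility.

\begin{lemma}\label{lem:fiber}
Let $(X,Y)$ be feasible. The map $Z\mapsto(V(Z),W(Z))$ is a bijection from the $2$-families with $X(Z)=X$ and $Y(Z)=Y$ to the pairs $(V,W)$ such that
\begin{equation}\label{e:fiber}
V\text{ is an antichain of }R,\qquad W\in\G,\qquad W\cap\dn V=\emptyset .
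\end{equation}
\end{lemma}

\begin{proof}
The map is injective because $Z$ is the union of the four sets in \eqref{e:layers}. The first two conditions in \eqref{e:fiber} are immediate for $V(Z)$ and $W(Z)$. The third holds because $w<v$, with $w\in W(Z)$ and $v\in V(Z)$, would extend to a chain $w<v<x$ in $Z$.

Conversely, let $(V,W)$ satisfy \eqref{e:fiber}, and put $Z=X\cup V\cup Y\cup W$. Every element of $V$ is strictly below an element of the antichain $X$. Hence $V$ is disjoint from $X$, and $\max(X\cup V)=X$. In the same way $Y$ is disjoint from $W$, and $\min(Y\cup W)=W$. So \eqref{e:layers} recovers the four given sets, and it remains to check that $Z$ is a $2$-family.

Each of $Z\cap F$ and $Z\cap D$ is a union of two antichains. A three-element chain in $Z$ must therefore meet both $D$ and $F$, and its elements in $D$ are its lowest ones. There are two cases.

Suppose that two of its elements lie in $F$. Then the chain is $z<v<x$, with $z\in Y\cup W$ and $v\in V$. Some $w\in W$ satisfies $w\le z$, which contradicts $W\cap\dn V=\emptyset$.

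Suppose that two of its elements lie in $D$. Then the chain is $w<y<z$, with $y\in Y$ and $z\in X\cup V$, and so $y<x$ for some $x\in X$. By feasibility there is a $2$-family $Z_0$ with $X(Z_0)=X$ and $Y(Z_0)=Y$. It contains an element $w_0<y$, and hence the chain $w_0<y<x$, which is impossible.
\end{proof}

The next lemma is the central step. It bounds the positive terms in \eqref{e:down} on one side of the boundary of $D$ by the negative terms in \eqref{e:up} on the other side.

\begin{lemma}\label{lem:key}
We have
\begin{align}
\sum_{a\in A}r_a\,\PP(u_a=2)&\le\sum_{b\in B}r_b\,\PP(u_b\ge1),\label{e:key1}\\
\sum_{b\in B}r_b\,\PP(d_b=2)&\le\sum_{a\in A}r_a\,\PP(d_a\ge1).\label{e:key2}
\end{align}
\end{lemma}

\begin{proof}
Passing to the dual poset exchanges $D$ with $F$, $A$ with $B$, and $u$ with $d$. It also exchanges upper and lower rook placements. So it suffices to prove \eqref{e:key1}. We prove it conditionally on $X(Z)=X$ and $Y(Z)=Y$, for each feasible pair $(X,Y)$. Averaging over the pairs then gives the result.

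We first identify the events involved. Every element strictly above $a\in A$ lies in $F$. The lower elements of the two-element chains in $Z\cap F$ are exactly the elements of $V(Z)$. So $u_a=2$ if and only if $a\in\dn V(Z)$. Every element above $b\in B$ also lies in $F$, so $u_b\ge1$ if and only if $b\in R$. Let $q(V)$ be the conditional probability that $V(Z)=V$. The conditional form of \eqref{e:key1} is then
\begin{equation}\label{e:goal}
\sum_V q(V)\,r(A\cap\dn V)\le r(B\cap R),
\end{equation}
where $V$ ranges over the antichains of $R$.

Put $\G_V=\{W\in\G: W\cap\dn V=\emptyset\}$. By Lemma~\ref{lem:fiber}, $q(V)$ is proportional to $\#\G_V$. The empty antichain is one of the choices for $V$, and $\G_\emptyset=\G$. Therefore
\begin{equation}\label{e:step1}
q(V)=\frac{\#\G_V}{\sum_{V'}\#\G_{V'}}\le\frac{\#\G_V}{\#\G}.
\end{equation}

Next, identify each antichain $W$ of $D$ with the filter of $D$ that it generates. These filters, ordered by inclusion, form a distributive lattice with $i(D)$ elements. The set $\G$ consists of the filters that contain an element strictly below each $y\in Y$, so it is up-closed. Since $\dn V$ is an ideal, $W$ avoids $\dn V$ if and only if its filter does. The filters of $D$ that avoid $\dn V$ form a down-closed set. They are precisely the filters of $D\setminus\dn V$, so there are $i(D\setminus\dn V)$ of them. Theorem~\ref{thm:fkg} now gives
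\begin{equation}\label{e:step2}
\frac{\#\G_V}{\#\G}\le\frac{i(D\setminus\dn V)}{i(D)}.
\end{equation}

The set $D\setminus\dn V$ is a filter of $D$, and it meets $A$ in $A\setminus\dn V$. The two properties of the upper rook placement on $D$ show that
\begin{equation}\label{e:step3}
\log i(D\setminus\dn V)\le r(A\setminus\dn V)=\log i(D)-r(A\cap\dn V).
\end{equation}
Together, \eqref{e:step1}, \eqref{e:step2} and \eqref{e:step3} say that $r(A\cap\dn V)\le\log(1/q(V))$ whenever $q(V)>0$. Hence
\[
\sum_Vq(V)\,r(A\cap\dn V)\ \le\sum_{V:\,q(V)>0}q(V)\log\frac1{q(V)}\ \le\ \log i(R)\ \le\ r(B\cap R).
\]
The second inequality holds because $q$ is a probability distribution on the $i(R)$ antichains of $R$, so that its entropy is at most $\log i(R)$. The third holds because $R$ is an ideal of $F$ and $(r_b)$ is a lower rook placement on $F$. This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
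Take the weights fixed above, which exist by Lemma~\ref{lem:rook}. By Lemma~\ref{lem:toggle}, twice the left side of \eqref{e:main} equals
\[
\sum_{a\in A}r_a\bigl(\PP(u_a=2)-\PP(d_a\ge1)\bigr)+\sum_{b\in B}r_b\bigl(\PP(d_b=2)-\PP(u_b\ge1)\bigr).
\]
Adding \eqref{e:key1} and \eqref{e:key2} shows that this is at most zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:halving}]
Let
\[
D=\{p\in P:\ t(P\setminus\dn p)>\tfrac12t(P)\}.
\]
If $p'\le p$ then $P\setminus\dn p'\supseteq P\setminus\dn p$, so $D$ is an ideal. Apply Theorem~\ref{thm:main} to $D$. Since $P$ is nonempty, $A\cup B$ is nonempty, so the left side of \eqref{e:main} has at least one term. Some term must be nonpositive. Every term indexed by $A$ is positive, by the definition of $D$. Hence some $x\in B$ has $t(P\setminus\up x)\le\frac12t(P)$. As $x\notin D$, we also have $t(P\setminus\dn x)\le\frac12t(P)$. This proves \eqref{e:halving}.

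The bound $c(P)\le\log t(P)$ now follows by induction on $\#P$. For the empty poset both sides are zero. Otherwise, Lemma~\ref{lem:recursion} with this element $x$ gives
\[
c(P)\le1+\log\bigl(t(P)/2\bigr)=\log t(P).\qedhere
\]
\end{proof}

In Example~\ref{ex:small} the ideal in this proof is $D=\{p_1\}$, so $A=\{p_1\}$ and $B=\{p_2,p_4\}$. The rook placements are $r_{p_1}=1$, $r_{p_2}=\log3$ and $r_{p_4}=1$. The left side of \eqref{e:main} is $(1-3\log3+0)/14$, which is negative.

\begin{remark}\label{rem:height2}
Suppose that $P$ is nonempty and has no three-element chain. Then $t(P)=2^{\#P}$. Every element of $P$ is toggleable in the ideal $\min P$, so Lemma~\ref{lem:jag} gives $c(P)=\#P=\log t(P)$. Also, $t(P\setminus\dn x)=\frac12t(P)$ for each minimal $x$, and $t(P\setminus\up x)=\frac12t(P)$ for each maximal $x$. So every element has equality in at least one half of \eqref{e:halving}, and the fraction $\frac12$ cannot be lowered for any such poset.
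\end{remark}

\subsection{Computing the optimal constant}\label{ssec:constant}

It remains to translate from $2$-families back to ideals.

\begin{proof}[Proof of Theorem~\ref{thm:search}]
A strategy with at most $k$ questions has at most $2^k$ outcomes, which gives the lower bound. By Theorem~\ref{thm:halving} and Lemma~\ref{lem:count},
\begin{equation}\label{e:final}
2^{c(P)}\le t(P)\le\binom{i(P)}2+1 .
\end{equation}
If $P$ is nonempty then $i(P)\ge2$, so the right side is at most $i(P)^2/2$. This gives $c(P)\le2\log i(P)-1$.

If $m\ge1$ and $i(P)\le2^{m+1}$, then the right side of \eqref{e:final} is at most $2^{2m+1}-2^m+1$, which is less than $2^{2m+1}$. Since $c(P)$ is an integer, $c(P)\le2m$. Finally, an ideal of $K_{m,m}$ either is contained in the lower level or contains it, so $i(K_{m,m})=2^{m+1}-1$. By Remark~\ref{rem:height2}, $c(K_{m,m})=2m$. The ratio $c(K_{m,m})/\log i(K_{m,m})$ thus tends to $2$.
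\end{proof}

The lower bound in Lemma~\ref{lem:jag} applies to every run of a strategy that never errs. So $2$ remains the optimal constant if we allow such a strategy to be randomized and charge it only for its expected number of questions.

The ratio also tends to $2$ for the Boolean lattices $\mathcal B_n$, where the problem is to identify a monotone Boolean function of $n$ variables. Hansel \cite{Hansel} proved that
\[
c(\mathcal B_n)=\binom n{\lfloor n/2\rfloor}+\binom n{\lfloor n/2\rfloor+1},
\]
and Kleitman \cite{Kleitman} proved that $\log i(\mathcal B_n)\sim\binom n{\lfloor n/2\rfloor}$. Theorem~\ref{thm:search} therefore says that, relative to the information-theoretic bound, Boolean lattices are asymptotically as hard to search as any posets.

\subsection{Connections to locating a key}\label{ssec:key}

In the data location problem of \cite{LS1}, distinct real numbers $f(p)$ are stored at the elements of $P$, in such a way that $p<p'$ implies $f(p)<f(p')$. We are given a key $\kappa$. One step compares $\kappa$ with one stored number, and reports whether it is smaller, equal or larger. The task is to find the element storing $\kappa$, or to conclude that there is none.

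\begin{cor}\label{cor:key}
For every nonempty poset $P$, the data location problem can be solved with at most $\log t(P)\le2\log i(P)-1$ comparisons. The constant $2$ cannot be lowered.
\end{cor}

\begin{proof}
The set $I=\{p:f(p)<\kappa\}$ is an ideal, and a comparison at $p$ reveals whether $p\in I$. Run the strategy of Theorem~\ref{thm:halving} to find $I$, and stop early if a comparison reports equality. If $\kappa=f(p)$, then $p$ is minimal in $P\setminus I$, so by Lemma~\ref{lem:jag} the strategy examines $p$. Thus if no equality is reported, the key is absent.

For sharpness, take $P=K_{m,m}$ and $\kappa=0$. Store negative numbers on the lower level and positive numbers on the upper level. Any single entry can be changed to $0$ without violating the order, so all $2m$ entries must be examined.
\end{proof}

\section{Open questions}\label{sec:open}

Several related problems remain.

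\begin{enumerate}
\item What is the least number of ideals in a poset with $c(P)\ge k$? By \eqref{e:final} it is at least $2^{(k+1)/2}$ for $k\ge1$. An antichain of size $\lfloor k/2\rfloor$ placed below an antichain of size $\lceil k/2\rceil$ shows that it is at most $2^{\lfloor k/2\rfloor}+2^{\lceil k/2\rceil}-1$. These bounds differ by a factor of at most $3/2$. Is the upper bound exact?

\item Let $w(P)$ be the size of a largest antichain of $P$. Is $c(P)\le\log i(P)+w(P)$ for every $P$? Since $w(P)\le\log i(P)$, this would again give the constant $2$, and it would be a better bound for narrow posets.

\item Theorem~\ref{thm:halving} with antichains in place of $2$-families is false. The best fraction in that setting is the central element constant of Linial and Saks, which we have not determined. Can rook placements narrow the interval from $0.17$ to $0.197$ in which it is known to lie?

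\item Our strategy chooses each question by counting $2$-families, and we make no claim about its running time. Is there a polynomial-time strategy that asks at most $(2+o(1))\log i(P)$ questions?
\end{enumerate}

\end{document}
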